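\documentclass[a4paper,10pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ctw}{\mathbf{ctw}}
\newcommand{\pw}{\mathbf{pw}}
\newcommand{\td}{\mathbf{td}}
\newcommand{\tw}{\mathbf{tw}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Line}{\mathcal{L}}

\title{Approximating pathwidth, cutwidth and treedepth\\ in almost single-exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The fastest known parameterized algorithms for the pathwidth, the cutwidth and the treedepth of a graph run in time $2^{O(k^2)}n$, where $k$ is the optimum. No constant-factor approximation with dependence $2^{o(k^2)}$ was known, and for treedepth its existence is a well-known open problem. We give approximation schemes for all three parameters. For every $\eps\in(0,1]$, a decomposition within a factor $1+\eps$ of the optimum can be found deterministically in time $2^{O((k/\eps)\log^4(2k/\eps))}n^{O(1)}$. For pathwidth and treedepth, $k$ can even be replaced by the treewidth of the graph. The three results follow from one lemma on elimination games. It shows that some nearly optimal decomposition interacts with every separation of a balanced tree decomposition only a polylogarithmic number of times per separator vertex.
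\end{abstract}

\section{Introduction}

{\bf Computing width measures.} An algorithm that works along a decomposition of small width must first find the decomposition, and this step should not cost much more than the rest. For treewidth this is well understood. A constant-factor approximation in time $2^{O(k)}n^{O(1)}$ goes back to Robertson and Seymour~\cite{RS}. Korhonen~\cite{Kor} obtained ratio $2$ in time $2^{O(k)}n$, and Korhonen and Lokshtanov~\cite{KL} obtained ratio $1+\eps$ in time $k^{O(k/\eps)}n^4$.

For the linear measures, cutwidth and pathwidth, Pilipczuk~\cite{Pil} achieved a comparable dependence on $k$ in semi-complete digraphs. There they can be computed exactly in time $2^{O(k)}n^2$ and $2^{O(k\log k)}n^2$, respectively, and pathwidth has a polynomial-time $7$-approximation. These algorithms exploit the fact that sorting a semi-complete digraph by outdegree almost reveals an optimal decomposition. General graphs offer nothing similar. We ask whether an exponent that is nearly linear in $k$ can still be reached.

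\vskip 0.15cm

\noindent{\bf The quadratic barrier.} On general graphs the best exact algorithms take time $2^{O(k^2)}n$. This holds for pathwidth (Bodlaender and Kloks~\cite{BK}, see F\"urer~\cite{Fur}), for cutwidth (Thilikos, Serna and Bodlaender~\cite{TSB}) and for treedepth (Reidl, Rossmanith, S\'anchez Villaamil and Sikdar~\cite{RRSS}). The reason is the same in each case. A dynamic program passes over separators of size $\Theta(k)$, and it stores $\Theta(k)$ bits for each separator vertex.

In polynomial time, one can reach ratio $O(w\sqrt{\log w})$ for pathwidth~\cite{GJNW} and $O(w\log^{3/2}w)$ for treedepth~\cite{CNP}, where $w$ is the treewidth, and ratio $\log^{1+o(1)}n$ for cutwidth and pathwidth~\cite{BKS}. Bonnet~\cite{Bon} recently proved that a constant ratio is NP-hard to achieve for each of the three parameters. To the best of our knowledge, no constant ratio was known in time $2^{o(k^2)}n^{O(1)}$ for any of them. For treedepth, Kim, Kwon and Lee~\cite{KKL} record this as a well-known open problem.

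\vskip 0.15cm

\noindent{\bf Our results and techniques.} We obtain ratio $1+\eps$ for all three parameters, with an exponent that is linear in $k/\eps$ up to a polylogarithmic factor (Theorems~\ref{thm:td},~\ref{thm:pw} and~\ref{thm:ctw}). In particular, this solves the problem just mentioned. For pathwidth and treedepth the exponent depends only on $\eps$ and the treewidth, which may be much smaller than the optimum. Figure~\ref{fig:results} gives a summary.

The algorithms for pathwidth and cutwidth also accept digraphs, with the definitions used in~\cite{Pil}. Their running time is then governed by an undirected treewidth, so they complement the results on semi-complete digraphs and do not imply them.

\begin{figure}[t]
\centering
\begin{tabular}{|c|c|c|}
\hline
Problem & Previous results & This work\\
\hline
Pathwidth & exact in time $2^{O(k^2)}n$~\cite{BK,Fur} & ratio $1+\eps$\\
 & ratio $O(w\sqrt{\log w})$ in polynomial time~\cite{GJNW} & in time $2^{\widetilde O(w/\eps)}n^{O(1)}$\\[0.2cm]
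Cutwidth & exact in time $2^{O(k^2)}n$~\cite{TSB} & ratio $1+\eps$\\
 & ratio $\log^{1+o(1)}n$ in polynomial time~\cite{BKS} & in time $2^{\widetilde O(k/\eps)}n^{O(1)}$\\[0.2cm]
Treedepth & exact in time $2^{O(k^2)}n$~\cite{RRSS} & ratio $1+\eps$\\
 & ratio $O(w\log^{3/2}w)$ in polynomial time~\cite{CNP} & in time $2^{\widetilde O(w/\eps)}n^{O(1)}$\\
\hline
\end{tabular}
\caption{Algorithms for an $n$-vertex graph with optimum $k$ and treewidth $w=O(k)$. Here $\widetilde O(x)$ stands for $O(x\log^4 2x)$.}
\label{fig:results}
\end{figure}

The idea is easiest to see for treedepth, which is the number of rounds needed to delete a graph when every round deletes one vertex from each connected component. Fix a tree decomposition of logarithmic height, and one of its separators. The dynamic program has to remember a deletion made below the separator only if, at that time, the deleted vertex was still connected to the separator. An optimal strategy may make $\Theta(k^2)$ such deletions.

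We slow the optimal strategy down by a factor $1+\eps$, and use the spare rounds to delete separators that are collecting too many deletions for their current size. Many separators may need attention at once, but they can be handled together by a binary search on their depth in the tree decomposition. The search has only $O(\log\log n)$ steps, and such factors can be absorbed in the running time. The strategy obtained in this way is never computed. Its existence shows that the dynamic program may discard every state with a long description.

The second observation is that pathwidth and cutwidth are elimination games too. Regard a path decomposition as a schedule of events that introduce and forget vertices. A round removes a first and a last event, and the remaining events fall apart into irreducible pieces that can be scheduled one after another. The number of rounds is the size of the largest bag. Thus one lemma serves all three problems.

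Several ingredients come from earlier work. Bounding the number of alternations between the two sides of a separation is the idea behind typical sequences~\cite{BK}. It was made explicit, for optimal solutions and with quadratic bounds, by Boja\'nczyk and Pilipczuk~\cite{BP} and by Giannopoulou et al.~\cite{GPRTW}. Lampis~\cite{Lam} used tree decompositions of logarithmic height to design approximation schemes, by rounding the numbers in the tables. Splitting a layout at minimum cuts underlies the algorithms of Tamaki~\cite{Tam} and Nagamochi~\cite{Nag}. Our schedules are instances of the cumulative cost problem of Abdel-Wahab and Kameda~\cite{AK}, and for pathwidth the irreducible pieces are those of the Dulmage--Mendelsohn decomposition~\cite{DM}.

\vskip 0.15cm

\noindent{\bf Organization.} Section~\ref{sec:prel} contains the definitions. Section~\ref{sec:games} proves the lemma on elimination games. We apply it to treedepth in Section~\ref{sec:td}, and to pathwidth and cutwidth in Section~\ref{sec:linear}. Section~\ref{sec:concl} lists some open questions.

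\section{Preliminaries}\label{sec:prel}

\subsection{Notation and width parameters}

Logarithms are to base $2$, and $n$ is the number of vertices of the input. Graphs and digraphs have no loops or parallel arcs. We identify a graph with the digraph that has two opposite arcs for each edge. The treewidth $\tw(G)$ of a digraph is that of its underlying graph. The \emph{line graph} $\Line(G)$ has the arcs of $G$ as vertices, two of them being adjacent if they share an end.

\begin{definition}
The \emph{width} of an ordering of $V(G)$ is the largest number of arcs leading from a prefix to its complement. The \emph{cutwidth} $\ctw(G)$ is the least width of an ordering.
\end{definition}

\begin{definition}
A \emph{path decomposition} of $G$ is a sequence of vertex sets, called bags, such that the bags containing any given vertex form a non-empty interval, and for every arc $(u,v)$ the first bag containing $v$ is not later than the last bag containing $u$. Its width is the largest size of a bag minus one. The \emph{pathwidth} $\pw(G)$ is the least width of a path decomposition.
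\end{definition}

For graphs these are the usual notions.

\begin{definition}
The \emph{treedepth} $\td(G)$ of a graph is $0$ if $G$ is empty, it is $1+\min_v\td(G-v)$ if $G$ is connected, and otherwise it is the largest treedepth of a component.
\end{definition}

Treedepth does not increase when we pass to a subgraph. For a \emph{$K$-labelling} $\rho\colon V(G)\to\{1,\dots,K\}$, let $G^{\geq i}$ be the subgraph induced by the vertices of label at least $i$. The labelling is \emph{proper} if, for every $i$, each component of $G^{\geq i}$ has at most one vertex of label $i$. These are the vertex rankings of~\cite{Rank} with the order reversed. We have $\td(G)\leq K$ if and only if $G$ has a proper $K$-labelling, and such a labelling gives an elimination forest of height at most $K$ in polynomial time.

\subsection{Balanced tree decompositions}

A \emph{$(p,h)$-decomposition} of a graph $H$, where $p\geq1$, is a rooted tree decomposition $(T,(B_t)_{t\in V(T)})$ in which every node has at most two children, every bag has at most $p$ vertices, and the depths of the nodes lie in $\{0,\dots,h\}$.

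\begin{lemma}[\cite{Kor,BH}]\label{lem:balanced}
Given an $n$-vertex graph of treewidth at most $w$, where $w\geq 1$, one can compute in time $2^{O(w)}n^{O(1)}$ a $(p,h)$-decomposition with $p=O(w)$, $h=O(\log n)$ and $n^{O(1)}$ nodes.
\end{lemma}

The \emph{adhesion} $A_t$ of a node $t$ is the intersection of $B_t$ with the bag of its parent; it is empty at the root. The \emph{inside} $V_t$ is the union of the bags in the subtree of $t$, minus $A_t$. The vertices of $V_t$ occur in no bag outside that subtree. This gives the following standard facts.
\begin{itemize}
\item[(T1)] Every neighbour of a vertex of $V_t$ lies in $V_t\cup A_t$. Hence a connected set that avoids $A_t$ is contained in $V_t$ or disjoint from it.
\item[(T2)] If $s$ is a descendant of $t$, then $V_s\subseteq V_t$ and $A_s\subseteq V_t\cup A_t$. If $s$ and $t$ are incomparable, then $V_s\cap V_t=\emptyset$. If $A_s$ meets $V_t$, then $s$ is a proper descendant of $t$.
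\item[(T3)] The set $V_t\cup A_t$ is the disjoint union of $B_t$ and the sets $V_s$, where $s$ ranges over the children of $t$.
\end{itemize}

If $G$ has a $(p,h)$-decomposition, then $\pw(G)+1$ and $\td(G)$ are at most $p(h+1)$; consider the unions of bags along root-to-leaf paths. Moreover, $\ctw(G)\leq\pw(\Line(G))+1$. To see this, choose for each vertex of $G$ a bag that contains all arcs incident with it, and order the vertices as these bags are ordered.

\section{Elimination games}\label{sec:games}

Throughout this section, $H$ is a graph with a fixed $(p,h)$-decomposition.

\begin{definition}
An \emph{elimination game} on $H$ consists of a family of non-empty connected subsets of $V(H)$, called \emph{positions}, together with a positive integer $\val(C)$ and a set of \emph{moves} for each position $C$. A move in $C$ removes a set of one or two vertices of $C$, and partitions the rest of $C$ into positions, its \emph{children}. We require the following.
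\begin{itemize}
\item[(G1)] Every position $C$ has a \emph{greedy} move, in which all children have value at most $\val(C)-1$.
\item[(G2)] If $x\in C$ belongs to some adhesion, then $C$ has a move that removes $x$ and in which all children have value at most $\val(C)$.
\end{itemize}
\end{definition}

Suppose that $V(H)$ is partitioned into \emph{starting positions}. A \emph{strategy} is a rooted forest of positions. Its roots are the starting positions, one move is chosen at each node $C$, and the children of $C$ are the children of this move. We write $M(C)$ for the set removed by the move. The \emph{height} of a strategy is the largest number of positions on a root-to-leaf path. Every vertex is removed exactly once, and the positions that contain it form a path starting at a root.

For a node $t$ of the decomposition, a position $C$ of a strategy is \emph{$t$-mixed} if $C\cap A_t\neq\emptyset$. It is \emph{$t$-costly} if it is $t$-mixed and $M(C)\cap V_t\neq\emptyset$.

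Given positive integers $k$ and $m$, we use the following notation in the rest of the paper:
\begin{equation}\label{eq:param}
K=k+\Big\lfloor\frac{k-1}{m}\Big\rfloor,\quad J=\lfloor\log K\rfloor+1,\quad L=\lfloor\log(h+1)\rfloor+1,\quad R=p\big(2+12(m+1)J^2L\big).
\end{equation}

\begin{lemma}\label{lem:main}
If all starting positions have value at most $k$, then there is a strategy of height at most $K$ that has at most $R$ $t$-costly positions, for every node $t$.
\end{lemma}

\begin{proof}
We describe the moves along a branch $C_1\supset C_2\supset\cdots$, where $C_1$ is a starting position. The move in $C_i$ is made in \emph{round} $i$, and we write $M_i=M(C_i)$. It will depend only on $C_1,\dots,C_i$ and the earlier moves, so the description defines a strategy.

The rounds divisible by $m+1$ are \emph{spare}. They are handed out in rotation to $J$ \emph{agents}, numbered $0,\dots,J-1$. Thus each agent owns one of any $P=(m+1)J$ consecutive rounds. In a round that it owns, an agent may name a vertex of the current position that belongs to an adhesion, and we then remove this vertex by a move from (G2). In all other rounds we make a greedy move.

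\vskip 0.15cm
\noindent{\bf The height.} Values never increase along a branch, and they decrease in every round that is not spare. If $C_d$ exists, then at least $(d-1)\frac{m}{m+1}$ of the first $d-1$ rounds are not spare. Since $\val(C_d)\geq1$, this number is at most $k-1$. Hence $d\leq K$.

\vskip 0.15cm
\noindent{\bf The agents.} Put $\lambda=4PL$. For $r\in\{0,\dots,J-1\}$, divide the rounds into consecutive \emph{$r$-periods} of $2^r$ rounds each. Let $I$ be an $r$-period with last round $\tau$, suppose that the branch reaches $C_{\tau+1}$, and let $Y=\bigcup_{i\in I}M_i$. A node $t$ is \emph{overloaded by $I$} if
\[
0<\lambda\,|A_t\cap C_{\tau+1}|\leq|Y\cap V_t|.
\]
We claim that agent $r$ can use its rounds in the next $r$-period to ensure the following.
\begin{quote}
$(\ast)$\quad If the branch reaches $C_{\tau+2^r+1}$, then this position avoids $A_t$ for every $t$ overloaded by $I$.
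\end{quote}

Assume that some node is overloaded by $I$, as otherwise there is nothing to do. Since $|Y|\leq2^{r+1}$, we have $2^{r+1}\geq\lambda$, and in particular $2^r\geq P$. Call an overloaded node \emph{alive} as long as its adhesion meets the current position. The agent maintains an interval $[d_1,d_2]$ of integers that contains the depths of all alive nodes, starting with $[0,h]$. It works in phases until the interval is empty.

At the start of a phase, let $d=\lfloor(d_1+d_2)/2\rfloor$. Let $S$ consist of the topmost nodes among the alive nodes of depth at least $d$. In its rounds the agent names vertices of $\bigcup_{t\in S}A_t$, until the current position contains none of them. The nodes of $S$ are pairwise incomparable, so their insides are disjoint. The number of rounds that the agent uses in the phase is therefore at most
\[
\sum_{t\in S}|A_t\cap C_{\tau+1}|\leq\frac1\lambda\sum_{t\in S}|Y\cap V_t|\leq\frac{2^{r+1}}{\lambda}.
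\]

Let $C$ be the position at the end of the phase. By (T1) there are two cases.
\begin{itemize}
\item $C\subseteq V_t$ for some $t\in S$. By (T2), every node that is still alive is a proper descendant of $t$. The agent continues with the interval $[d+1,d_2]$.
\item $C$ is disjoint from $V_t\cup A_t$ for all $t\in S$. By (T2), no node in the subtree of a node of $S$ is still alive. These subtrees contain all nodes of depth at least $d$ that were alive at the start of the phase. The agent continues with the interval $[d_1,d-1]$.
\end{itemize}
Each phase at least halves the number of integers in the interval, so there are at most $L$ phases. In total the agent needs at most $L\cdot2^{r+1}/\lambda=2^r/(2P)$ rounds. In the next $r$-period it owns at least $\lfloor2^r/P\rfloor\geq2^r/(2P)$ rounds. This proves $(\ast)$.

\vskip 0.15cm
\noindent{\bf The costly positions.} Fix a node $t$ and a vertex $a\in A_t$. Let $C_1,\dots,C_e$ be the positions that contain $a$, and put $\beta_i=|A_t\cap C_i|$. Then $\beta_1\geq\dots\geq\beta_e\geq1$. Give round $i\leq e$ the \emph{charge} $1/\beta_i$ if $M_i$ meets $V_t$, and charge $0$ otherwise. We show that the total charge is at most $2+3J\lambda$.

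The last two rounds have charge at most $2$ together. For $i\leq e-2$, let $r$ be such that $2^{r+1}\leq e-i<2^{r+2}$. As $e\leq K$, we have $0\leq r<J$. Let $I$ be the $r$-period containing $i$, with $\tau$ and $Y$ as above. Then
\[
\tau+2^r+1\leq i+2^{r+1}\leq e,
\]
so $a\in C_{\tau+2^r+1}$. By $(\ast)$, the node $t$ is not overloaded by $I$, which means that $|Y\cap V_t|<\lambda\beta_{\tau+1}$. The sets $M_j$ are pairwise disjoint, so at most $|Y\cap V_t|$ rounds of $I$ have non-zero charge. Each of these charges is at most $1/\beta_{\tau+1}$. Hence the whole period $I$ has charge less than $\lambda$. The rounds $i$ with a given value of $r$ form an interval of length at most $2^{r+1}$, which meets at most three $r$-periods. The bound $2+3J\lambda$ follows.

Now sum over $a\in A_t$. A $t$-costly position $C$ is counted $|A_t\cap C|$ times, each time with charge $1/|A_t\cap C|$. So the number of $t$-costly positions is at most $p(2+3J\lambda)=R$.
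\end{proof}

Our algorithms will run in time $(2pK)^{O(R)}n^{O(1)}$. The next lemma converts this to the announced bound.

\begin{lemma}\label{lem:time}
Let $w\geq1$, $\eps\in(0,1]$ and $m=\lceil1/\eps\rceil$. If $p=O(w)$, $h=O(\log n)$ and $k\leq p(h+1)+1$, then
\[
(2pK)^{O(R)}\leq 2^{O((w/\eps)\log^4(2w/\eps))}\cdot n^{O(1)}.
\]
\end{lemma}

\begin{proof}
Put $x=w/\eps$ and assume $n\geq4$. Each of $J$, $L$ and $\log(2pK)$ is $O(\log2x+\log\log n)$. Therefore $R\log(2pK)=O(x(\log 2x+\log\log n)^4)$. If $x\geq\sqrt{\log n}$, this is $O(x\log^42x)$. Otherwise it is $O(\sqrt{\log n}\,(\log\log n)^4)=O(\log n)$.
\end{proof}

\section{Algorithm for treedepth}\label{sec:td}

Let $G$ be a graph with a $(p,h)$-decomposition, and write $G_t=G[V_t\cup A_t]$.

\begin{definition}
Let $\rho$ be a proper $K$-labelling of $G_t$. Its \emph{$t$-signature} consists of
\begin{itemize}
\item the restriction of $\rho$ to $A_t$;
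\item for every $i$, the partition of $\{a\in A_t:\rho(a)\geq i\}$ given by the components of $G_t^{\geq i}$;
\item the set of \emph{marks}: pairs $(i,Q)$, where $Q$ is a class of the $i$-th partition and the component of $G_t^{\geq i}$ containing $Q$ has a vertex of $V_t$ with label $i$.
\end{itemize}
A signature is \emph{light} if it has at most $R$ marks.
\end{definition}

The partitions only get coarser as $i$ decreases. So all of them can be described by one forest on $A_t$ with edge labels in $\{1,\dots,K\}$, the $i$-th partition being given by the edges of label at least $i$. There are at most $pK$ possible marks, and $R\geq p$. Hence the number of light $t$-signatures is $(2pK)^{O(R)}$.

\begin{lemma}\label{lem:td-light}
If $\td(G)\leq k$, then $G$ has a proper $K$-labelling whose restriction to every $G_t$ has a light $t$-signature.
\end{lemma}

\begin{proof}
Consider the following game on $G$. The positions are all non-empty connected sets $C$, with $\val(C)=\td(G[C])$. A move removes one vertex, and its children are the components of the rest. The definition of treedepth gives (G1), and its monotonicity gives (G2).

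Apply Lemma~\ref{lem:main}, starting from the components of $G$, and label each vertex with the round in which it is removed. The positions of round $i$ are the components of $G^{\geq i}$, so the labelling is proper. A mark $(i,Q)$ at $t$ is witnessed by a vertex of $V_t$ with label $i$ whose component in $G^{\geq i}$ meets $A_t$. The position that removes this vertex is $t$-costly. Distinct marks have distinct witnesses, and hence give distinct positions. So there are at most $R$ marks.
\end{proof}

\begin{lemma}\label{lem:td-replace}
Let $s$ be a child of $t$, and let $\rho$ be a proper $K$-labelling of $G_t$. Replace its restriction to $G_s$ by a proper $K$-labelling with the same $s$-signature. Then the result is proper and has the same $t$-signature as $\rho$.
\end{lemma}

\begin{proof}
Only labels in $V_s$ change. Fix $i$. Under either labelling, a component of $G_t^{\geq i}$ that is contained in $V_s$ is a component of $G_s^{\geq i}$, so it has at most one vertex of label $i$.

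Consider the other components. Paths enter and leave $V_s$ through $A_s$, and the two partitions of $A_s$ agree. So these components partition the vertices outside $V_s$ in the same way under both labellings. In each of them, the number of vertices of $V_s$ with label $i$ equals the number of marks $(i,Q)$ of the $s$-signature with $Q$ contained in the component. This number does not change. Since $V_s\subseteq V_t$, both claims follow.
\end{proof}

\begin{theorem}\label{thm:td}
There is an algorithm which, given $\eps\in(0,1]$ and a graph $G$ of treewidth at most $w$, where $w\geq1$, outputs an elimination forest of $G$ of height at most $(1+\eps)\td(G)$ in time $2^{O((w/\eps)\log^4(2w/\eps))}n^{O(1)}$.
\end{theorem}

\begin{proof}
Compute a decomposition by Lemma~\ref{lem:balanced}, let $m=\lceil1/\eps\rceil$, and fix $k$. Working bottom-up, we compute for each node $t$ a table of proper $K$-labellings of $G_t$, with at most one entry for each light signature.

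To fill the table of $t$, try every choice of one entry for each child and of a $K$-labelling of $B_t$ that agrees with these entries. By (T3), each choice defines a labelling of $G_t$. Store it if it is proper, its signature is light, and that signature is not yet present. All tables are computed in time $(2pK)^{O(R)}n^{O(1)}$.

Any entry at the root is a proper $K$-labelling of $G$. Conversely, suppose that $\td(G)\leq k$, and let $\rho^*$ be given by Lemma~\ref{lem:td-light}. We claim that the table of each node $t$ has an entry with the $t$-signature of $\rho^*$. By induction the children of $t$ have such entries. Combine them with the restriction of $\rho^*$ to $B_t$. By Lemma~\ref{lem:td-replace}, applied once for each child, the result is proper and has the required signature. So the table of the root is non-empty.

We try $k=1,2,\dots$ until the first success. It occurs for some $k\leq\td(G)\leq p(h+1)$, and then $K\leq(1+\eps)\td(G)$. Lemma~\ref{lem:time} bounds the running time.
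\end{proof}

\section{Algorithms for pathwidth and cutwidth}\label{sec:linear}

\subsection{Event systems}

We treat both parameters through a scheduling problem.

\begin{definition}
An \emph{event system} is an acyclic digraph $\Gamma$ whose vertices, called \emph{events}, have weights $c(x)\in\{+1,-1\}$. Its arcs are called \emph{constraints}. The weight $c(U)$ of a set or sequence of events is the sum of their weights. A \emph{schedule} of $W\subseteq V(\Gamma)$ is an ordering of $W$ in which $x$ precedes $y$ for every constraint $(x,y)$ inside $W$. The \emph{peak} of a sequence of events is the largest weight of a prefix, including the empty one. We write $\val(W)$ for the least peak of a schedule of $W$.
\end{definition}

A set $U\subseteq W$ is \emph{initial in $W$} if no constraint leads from $W\setminus U$ to $U$. Prefixes of schedules are initial, and initial sets are closed under union and intersection. The set $W$ is \emph{balanced} if $c(W)=0$ and all its initial sets have non-negative weight. An \emph{atom} is a non-empty balanced set $W$ in which all initial sets other than $\emptyset$ and $W$ have positive weight.

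\begin{lemma}\label{lem:atoms}
The following holds.
\begin{itemize}
\item[(a)] Every balanced set $W$ has a partition into atoms $W_1,\dots,W_r$ such that $\val(W_j)\leq\val(W)$ for all $j$, and no constraint leads from a later atom to an earlier one.
\item[(b)] Every atom is connected in the underlying graph of $\Gamma$.
\item[(c)] Let $W$ be an atom. Suppose that $a\in W$ has weight $+1$ and no predecessor in $W$, and that $b\in W$ has weight $-1$ and no successor in $W$. Then $W\setminus\{a,b\}$ is balanced.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), take a maximal chain $\emptyset=U_0\subsetneq\dots\subsetneq U_r=W$ of initial sets of weight $0$, and put $W_j=U_j\setminus U_{j-1}$. If $U$ is initial in $W_j$, then $U_{j-1}\cup U$ is initial in $W$ and has weight $c(U)$. By the maximality of the chain, $W_j$ is an atom. If $X$ is a prefix of a schedule of $W$, then
\[
c(X)=c(X\cap U_{j-1})+c(X\cap W_j)+c(X\cup U_j)\geq c(X\cap W_j),
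\]
because $c(U_j)=0$ and the sets $X\cap U_{j-1}$ and $X\cup U_j$ are initial. So restricting a schedule to $W_j$ does not increase its peak.

For (b), suppose that an atom splits into two non-empty parts with no constraint between them. Both parts are initial, so both have positive weight. This is impossible, as the total weight is $0$.

For (c), let $U$ be initial in $W\setminus\{a,b\}$. Then $U\cup\{a\}$ is initial in $W$ and differs from $\emptyset$ and $W$. Hence $c(U)+1\geq1$.
\end{proof}

A $(p,h)$-decomposition of the underlying graph of $\Gamma$ is \emph{admissible} if every event that belongs to an adhesion is a source of weight $+1$ or a sink of weight $-1$. In a schedule of $V(\Gamma)$, a \emph{block} of $V_t$ is a maximal sequence of consecutive events that belong to $V_t$.

\begin{lemma}\label{lem:blocks}
Let $\Gamma$ be an event system with an admissible $(p,h)$-decomposition. Suppose that $V(\Gamma)$ is balanced and $\val(V(\Gamma))\leq k$. Then $V(\Gamma)$ has a schedule of peak at most $K$ in which every set $V_t$ has at most $7R$ blocks.
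\end{lemma}

\begin{proof}
We first define an elimination game, then turn a strategy into a schedule, and finally count the blocks.

\vskip 0.15cm
\noindent{\bf The game.} The positions are the atoms. A move in $W$ removes two events $a,b$ as in Lemma~\ref{lem:atoms}(c), and partitions the rest as in Lemma~\ref{lem:atoms}(a).

Take an optimal schedule of an atom $W$, with first event $a_0$ and last event $b_0$. The sets $\{a_0\}$ and $W\setminus\{b_0\}$ are initial, so $c(a_0)=+1$ and $c(b_0)=-1$. In particular, $\val(W)\geq1$. Deleting $a_0$ and $b_0$ lowers the peak by one, which gives (G1). Let $x\in W$ belong to an adhesion. If $x$ is a source of weight $+1$, remove $x$ and $b_0$. If it is a sink of weight $-1$, remove $a_0$ and $x$. In both cases the deleted event of weight $+1$ precedes the deleted event of weight $-1$, so the peak does not increase. This gives (G2).

Partition $V(\Gamma)$ into starting positions by Lemma~\ref{lem:atoms}(a), and take the strategy from Lemma~\ref{lem:main}. Add a \emph{top node} that removes nothing and has the starting positions as its children.

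\vskip 0.15cm
\noindent{\bf The schedule.} At every node, order the children so that no constraint leads from a later child to an earlier one. This is possible by Lemma~\ref{lem:atoms}(a). Schedule a position that removes $a$ and $b$ recursively: first $a$, then its children in the chosen order, and then $b$. At the top node, concatenate the schedules of the children. The result is a schedule of $V(\Gamma)$. Every position has weight $0$, so the peak equals the height of the strategy and is at most $K$. Choose the orders so that the total number of blocks, summed over all sets $V_s$, is as small as possible.

Fix a node $t$. By (T1), a position that is not $t$-mixed is either \emph{inner}, that is, contained in $V_t$, or \emph{outer}, that is, disjoint from $V_t\cup A_t$. We claim that no node has four consecutive non-empty runs of children $X,Z,X',Z'$ such that $X,X'$ consist of inner positions and $Z,Z'$ of outer positions.

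Suppose otherwise, and swap $Z$ with $X'$. No constraint joins them, so the new order is allowed. Let $x$ be the last event of $X$ and $y$ the first event of $Z'$. Let $z_1,z_2$ be the first and last events of $Z$, and $x_1,x_2$ those of $X'$. The swap replaces the consecutive pairs
\[
(x,z_1),\ (z_2,x_1),\ (x_2,y)\qquad\text{by}\qquad(x,x_1),\ (x_2,z_1),\ (z_2,y).
\]
For a node $s$, let $\delta(u,v)$ be $1$ if exactly one of $u,v$ lies in $V_s$, and $0$ otherwise. The two ends of the schedule do not change, so the number of blocks of $V_s$ changes by half the change in the sum of $\delta$ over these pairs. By (T2) there are two cases.
\begin{itemize}
\item If $V_s\subseteq V_t$, then $\delta$ vanishes among $z_1,z_2,y$. The sum changes by $\delta(x,x_1)-\delta(x,z_1)-\delta(z_1,x_1)\leq0$. For $s=t$ the change is $-2$.
\item If $V_s$ contains $V_t$ or is disjoint from it, then $\delta$ vanishes among $x,x_1,x_2$. The sum changes by $\delta(z_2,y)-\delta(z_2,x)-\delta(x,y)\leq0$.
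\end{itemize}
So the total number of blocks drops, a contradiction. This proves the claim. It follows that at a node with $q$ $t$-mixed children, the inner children form at most $2(q+1)$ runs.

\vskip 0.15cm
\noindent{\bf Counting the blocks.} Call a $t$-mixed position $W$ \emph{quiet} if $M(W)$ avoids $V_t\cup A_t$ and $W$ has exactly one $t$-mixed child $W'$. We show that a quiet position has no inner children.

Let $U$ be the union of the inner children that come before $W'$, and consider a constraint from $x\in W$ to an event of $U$. By (T1) we have $x\in V_t\cup A_t$, so $x\notin M(W)$. By the choice of the order, $x$ lies in a child that comes before $W'$. This child is not $t$-mixed and it meets $V_t\cup A_t$, so it is inner. Thus $U$ is initial in $W$. Since $c(U)=0$, $U\neq W$ and $W$ is an atom, $U$ is empty. Symmetrically, the union of the inner children after $W'$ has weight $0$ and an initial complement, so it is empty too.

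The $t$-mixed positions and the top node form a tree. It has at most $p$ leaves, because a $t$-mixed position without $t$-mixed children removes an event of $A_t$. Hence at most $p-1$ of its nodes have $q\geq2$ children in this tree, and these numbers $q$ sum to at most $2p$. A node of the tree that is not quiet is the top node, or is $t$-costly, or removes an event of $A_t$, or has $q\geq2$. There are at most $R+2p$ such nodes. Together they have at most $4(R+2p)+4p$ runs of inner children.

Every event of $V_t$ lies in one of these runs or is removed by a $t$-costly position. So $V_t$ has at most $4R+12p+2R$ blocks. This is at most $7R$, as $R\geq26p$.
\end{proof}

\subsection{Dynamic programming}

\begin{lemma}\label{lem:dp}
There is an algorithm which, given $k$, $m$, and an event system $\Gamma$ with $V(\Gamma)$ balanced, together with an admissible $(p,h)$-decomposition, outputs a schedule of $V(\Gamma)$ of peak at most $K$ or correctly concludes that $\val(V(\Gamma))>k$. It runs in time $(2pK)^{O(R)}$ times a polynomial in the size of the input.
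\end{lemma}

\begin{proof}
A \emph{segmented schedule} of a node $t$ is a schedule of $V_t\cup A_t$ that is cut into consecutive segments. Each segment is either a single event of $A_t$, or a non-empty sequence of events of $V_t$, called a \emph{$V_t$-segment}. Its \emph{signature} is obtained by replacing every $V_t$-segment with the pair formed by its weight and its peak. The signature is \emph{light} if it has at most $7R$ such pairs and all their entries have absolute value at most $K$. There are $(2pK)^{O(R)}$ light signatures.

Working bottom-up, we compute for each node $t$ a table of segmented schedules, with at most one entry for each light signature. To fill it, choose one entry for each child $s$ of $t$. The \emph{items} are the $V_s$-segments of the chosen entries and the individual events of $B_t$. Order the items in every way that is consistent with the chosen entries. Then group consecutive items contained in $V_t$ into $V_t$-segments in every possible way. For each choice of entries this gives at most $p!\cdot6^{14R+p}$ candidates. Store a candidate if it respects the constraints, its signature is light, and that signature is not yet present. If the root has an entry with a single segment, output it; its peak is at most $K$. Otherwise conclude that $\val(V(\Gamma))>k$.

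Suppose that $\val(V(\Gamma))\leq k$, and let $\sigma$ be the schedule from Lemma~\ref{lem:blocks}. Restrict it to $V_t\cup A_t$, and take the blocks of $V_t$ in $\sigma$ as the $V_t$-segments. This gives a segmented schedule $\sigma_t$. All prefixes of $\sigma$ have weight between $0$ and $K$, so the signature of $\sigma_t$ is light.

We claim that the table of $t$ has an entry with this signature. For a child $s$, every block of $V_s$ lies within a block of $V_t$. So $\sigma_t$ arises from the segmented schedules $\sigma_s$ of the children by some ordering and grouping of items. By induction, the tables of the children have entries with the same signatures as the $\sigma_s$. Apply the same ordering and grouping to these entries.

The resulting candidate respects the constraints. Indeed, a constraint with an end in some $V_s$ lies within $V_s\cup A_s$, and is respected by the entry of $s$. Every other constraint within $V_t\cup A_t$ joins two events of $B_t$, which are ordered as in $\sigma$. The weight and the peak of a concatenation are determined by the weights and peaks of its parts. So the candidate has the signature of $\sigma_t$, and the claim follows. At the root, $\sigma_t$ consists of a single segment.
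\end{proof}

\subsection{Algorithms}

\begin{theorem}\label{thm:pw}
There is an algorithm which, given $\eps\in(0,1]$ and a graph or digraph $G$ of treewidth at most $w$, where $w\geq1$, outputs a path decomposition of $G$ of width at most $(1+\eps)\pw(G)$ in time $2^{O((w/\eps)\log^4(2w/\eps))}n^{O(1)}$.
\end{theorem}

\begin{proof}
For each vertex $v$, create an event $v^+$ of weight $+1$ and an event $v^-$ of weight $-1$. Add the constraint $(v^+,v^-)$ for each vertex $v$, and the constraint $(v^+,u^-)$ for each arc $(u,v)$. Call this event system $\Gamma$. An initial set that contains $v^-$ also contains $v^+$, so $V(\Gamma)$ is balanced.

A schedule gives a path decomposition with one bag for each prefix, consisting of the vertices $v$ for which the prefix contains $v^+$ but not $v^-$. The largest size of a bag is the peak. Conversely, a path decomposition gives a schedule whose peak is the largest size of a bag: between consecutive bags, list first the events $v^-$ of the vertices that leave, and then the events $v^+$ of those that enter. Hence $\val(V(\Gamma))=\pw(G)+1$.

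Compute a decomposition of the underlying graph of $G$ by Lemma~\ref{lem:balanced}, and replace each vertex by its two events. This gives an admissible decomposition of $\Gamma$, with $p=O(w)$ and $h=O(\log n)$. Let $m=\lceil1/\eps\rceil$, and apply Lemma~\ref{lem:dp} for $k=1,2,\dots$ until the first success. It occurs for some $k\leq\pw(G)+1\leq p(h+1)$. The resulting path decomposition has width at most
\[
K-1=(k-1)+\lfloor(k-1)/m\rfloor\leq(1+\eps)\pw(G).
\]
Lemma~\ref{lem:time} bounds the running time.
\end{proof}

For cutwidth, placing a vertex closes some arcs and opens others at the same moment. To express the net change by weights, we need to know which end of each arc comes first. The dynamic program will guess this.

\begin{theorem}\label{thm:ctw}
There is an algorithm which, given $\eps\in(0,1]$ and a graph or digraph $G$ with $\tw(\Line(G))\leq w$, where $w\geq1$, outputs an ordering of $V(G)$ of width at most $(1+\eps)\ctw(G)$ in time $2^{O((w/\eps)\log^4(2w/\eps))}n^{O(1)}$.
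\end{theorem}

\begin{proof}
A \emph{guess} $\theta$ names, for each arc $e$, one end $e_1$ as early and the other end $e_2$ as late. An arc is \emph{forward} if its tail is early. Let $g(v)$ be the number of forward arcs leaving $v$ minus the number of forward arcs entering $v$. Write $\partial(X)$ for the number of arcs from $X$ to $V(G)\setminus X$. Considering each arc separately, we see that
\begin{equation}\label{eq:cut}
\partial(X)=\sum_{v\in X}g(v)+\big|\{e: e_2\in X,\ e_1\notin X\}\big|.
\end{equation}

We define an event system $\Gamma_\theta$. Each vertex $v$ gets a chain of events, joined by constraints: first $\max(g(v),0)+1$ events of weight $+1$, and then $\max(-g(v),0)+1$ events of weight $-1$. Let $v^*$ be the last event of weight $+1$ in this chain. Each arc $e$ gets an event $e^+$ of weight $+1$ and an event $e^-$ of weight $-1$, with the constraints $(e^+,e^-)$, $(e^+,e_2^*)$ and $(e_1^*,e^-)$. The total weight is $0$.

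Let $U$ be an initial set, and let $X=\{v:v^*\in U\}$. The chain of $v$ contributes at least $g(v)$ to $c(U)$ if $v\in X$, and at least $0$ otherwise. The events of an arc $e$ contribute at least $0$, and they contribute $1$ if $e_2\in X$ and $e_1\notin X$. By~\eqref{eq:cut} we get $c(U)\geq\partial(X)\geq0$, so $V(\Gamma_\theta)$ is balanced. If $U$ is a prefix of a schedule and ends with $v^*$, then the chain of $v$ contributes at least $g(v)+1$, so $c(U)\geq\partial(X)+1$. Hence, for any $\theta$, a schedule of peak at most $K$ gives an ordering of width at most $K-1$, namely the order of the events $v^*$.

Conversely, take an optimal ordering of $V(G)$, and let $\theta$ agree with it. For each vertex $v$ in turn, schedule the pairs $e^+,e^-$ of the arcs with late end $v$, and then the chain of $v$. Let $X$ be the set of vertices before $v$. By~\eqref{eq:cut}, the weight during this step is at most $\max(\partial(X),\partial(X\cup\{v\}))+1$. So $\val(V(\Gamma_\theta))\leq\ctw(G)+1$ for this guess.

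Compute a decomposition of $\Line(G)$ by Lemma~\ref{lem:balanced}, and replace each arc by its two events. The arcs incident with a vertex $v$ form a clique of $\Line(G)$, so they lie in a common bag. Attach a new leaf to such a bag, containing a copy of the bag and the chain of $v$. To keep the tree binary, replace each old node by a binary tree of copies, through which the new leaves are attached. This can be done while increasing the height by a constant factor and an additive $O(\log n)$. A chain has at most $\deg(v)+2$ events. So for every $\theta$ we obtain an admissible decomposition of $\Gamma_\theta$ with $p=O(w)$ and $h=O(\log n)$. The tree and the adhesions do not depend on $\theta$.

We run the algorithm of Lemma~\ref{lem:dp} for all guesses at once. An entry at $t$ now also specifies $\theta$ on the arcs whose events lie in $V_t\cup A_t$. This determines the events of $V_t$ and all constraints within $V_t\cup A_t$. The signature also records $\theta$ on the arcs whose events lie in $A_t$. When filling the table of $t$, we try all guesses on the arcs of $B_t$ that agree with the entries chosen for the children. This costs a factor $2^{O(p)}$. Replacing the entry of a child $s$ by one with the same signature changes the guess only on arcs of $V_s$, and such arcs affect only chains in $V_s$. So the proof of Lemma~\ref{lem:dp} applies unchanged. If some guess has $\val(V(\Gamma_\theta))\leq k$, we find a guess together with a schedule of peak at most $K$.

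Let $m=\lceil1/\eps\rceil$, and try $k=1,2,\dots$ until the first success. It occurs for some $k\leq\ctw(G)+1\leq p(h+1)+1$, and gives an ordering of width at most $K-1\leq(1+\eps)\ctw(G)$. Lemma~\ref{lem:time} bounds the running time.
\end{proof}

\begin{corollary}\label{cor:all}
Let $G$ be a graph, and let $k\geq1$ be its pathwidth, its cutwidth or its treedepth. For every $\eps\in(0,1]$, a corresponding decomposition of value at most $(1+\eps)k$ can be computed in time $2^{O((k/\eps)\log^4(2k/\eps))}n^{O(1)}$.
\end{corollary}

\begin{proof}
We have $\tw(G)\leq\pw(G)<\td(G)$. Given an ordering of width $k$, form one bag for each vertex $v$, consisting of the arcs that cross the cut just before $v$ or the cut just after $v$, in either direction. This is a path decomposition of $\Line(G)$ with bags of size at most $4k$, so $\tw(\Line(G))\leq4\ctw(G)$. Now apply Theorems~\ref{thm:td},~\ref{thm:pw} and~\ref{thm:ctw}.
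\end{proof}

Theorems~\ref{thm:td} and~\ref{thm:pw} also show that treedepth and pathwidth have polynomial-time approximation schemes on graphs of treewidth $O(\log n/(\log\log n)^4)$.

\section{Conclusions}\label{sec:concl}

Our exponents are linear in $k$ only up to a factor $\log^4k$. One logarithm comes from the number of agents, one from the number of scales in the charging argument, one from the binary search, and one from the encoding of signatures. It would be interesting to remove them, and to obtain constant-factor approximations in time $2^{O(k)}n^{O(1)}$, as is possible for treewidth. The method relies on spare rounds, so it gives no improvement for exact computation. We leave open whether pathwidth, cutwidth or treedepth can be computed exactly in time $2^{o(k^2)}n^{O(1)}$.

\end{document}
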